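\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sL}{\mathscr{L}}
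\newcommand{\sF}{\mathscr{F}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\fin}{\operatorname{fin}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Ta}{\mathrm{Ta}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{The indefinite anticyclotomic main conjecture for non-ordinary modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the anticyclotomic main conjecture for the $p$-adic $L$-function of Bertolini, Darmon and Prasanna, for newforms whose residual representation has large image and is irreducible at $p$, with one inertial type excluded. The even weight, the slope and the power of $p$ in the level are arbitrary. We prove that the algebraic $\mu$-invariant vanishes, that one divisibility holds integrally, and that the conjecture depends only on the residual representation. We then deduce the full conjecture from Kato's cyclotomic main conjecture in weight less than $p$, which Fouquet and Wan have proved under a ramification hypothesis. The main new tool is a reciprocity law modulo $p$ on the perfectoid Igusa tower.
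\end{abstract}

\maketitle

\section{Introduction}

In \cite{BDP}, Bertolini, Darmon and Prasanna attached an anticyclotomic $p$-adic $L$-function $\sL(f)$ to a newform $f$ and an imaginary quadratic field $K$ in which $p$ and the primes dividing the level split. This is the indefinite setting, where the root number of $f$ over $K$ is $-1$. As a step towards a main conjecture in this setting, B\"uy\"ukboduk and Lei \cite{BL} showed that the sign forces the Rankin--Selberg $p$-adic $L$-function of a non-ordinary form to vanish on the whole anticyclotomic line. The function $\sL(f)$ does not vanish, and it is bounded whatever the slope of $f$. The main conjecture predicts that $\sL(f)^2$ generates the characteristic ideal of a Selmer group over the anticyclotomic $\Zp$-extension of $K$.

We prove this conjecture for newforms of any even weight, with any power of $p$ in the level, whose residual representation $\rb$ is irreducible at $p$ and satisfies the hypotheses of Section~\ref{sec:setup}. The precise statements are Theorems~\ref{thm:A} and~\ref{thm:B}. The first says that the $\mu$-invariants vanish, that the characteristic ideal contains $\sL(f)^2$, and that equality is a property of $\rb$ alone. The second gives the equality. It yields a $p$-converse theorem for Heegner cycles with no bound on the weight (Corollary~\ref{cor:converse}).

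For forms of level prime to $p$, Kobayashi and Ota \cite{KO} proved one divisibility up to a power of $p$, and we use their theorem. Lei and Zhao \cite{LZ} removed the power of $p$ for a class of forms of weight two and for forms congruent to these. Equality is known under various hypotheses at ordinary primes \cite{BCK,LPV} and at non-ordinary primes in weight two \cite{CW,BLV}. The lower bounds that come from Eisenstein congruences \cite{CLW22} need a prime of the level that does not split in $K$, so they do not apply directly to our fields. They enter here through their cyclotomic consequence, Kato's main conjecture \cite{FW,CLW26}. The behaviour of $\sL(f)$ and of the Selmer group under congruences was studied in weight two in \cite{LMX}, after Greenberg and Vatsal \cite{GV}. The idea of moving a main conjecture through a deformation space to forms that are ramified at $p$ is that of \cite{Nak,FW}.

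Most of our argument takes place in characteristic $p$. We use the level raising method of Bertolini--Darmon \cite{BD} and Howard \cite{How}. As in \cite{Zha,BCK}, sharpness comes from a rank zero formula. The difference is that we impose no local condition at $p$, and we attach a Heegner class to every vector in a supersingular representation of $\GL_2(\Qp)$. This representation is divisible as an Iwasawa module (Lemma~\ref{lem:div}), which produces bounded Iwasawa classes without logarithmic matrices. We then compute the localisation at $p$ of these classes on the perfectoid Igusa tower (Theorem~\ref{thm:rec}). This replaces the Perrin-Riou map, whose denominators are responsible for the power of $p$ in \cite{KO}. The computation is a characteristic $p$ relative of the $q$-expansions of completed cohomology introduced by Colmez and Wang \cite{ColW}.

We do not treat the case where $\rb$ is reducible at $p$, and we do not compare our result with the signed conjectures discussed in \cite{BL}. Theorem~\ref{thm:A} rests on published work only. The last assertion of Theorem~\ref{thm:B} uses the preprint \cite{FW}.

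\section{Set up}\label{sec:setup}

Let $p\ge 7$ be a prime. Let $K$ be an imaginary quadratic field whose discriminant $D_K<-4$ is odd or divisible by $8$, whose class number is prime to $p$, and in which $(p)=\p\p^c$ splits. We embed $\overline\QQ$ in $\mathbb C$ and in $\mathbb C_p$, the second embedding inducing $\p$. We write $\tau$ for complex conjugation and $\epsilon_K$ for the quadratic character of $K$. Let $N$ be a positive integer whose prime factors all split in $K$, and such that $p$ divides neither $N$ nor $\#(\ZZ/N)^\times$.

Let $K_\infty/K$ be the anticyclotomic $\Zp$-extension and $\Gamma$ its Galois group. The ring class field of conductor $p^\infty$ has Galois group $G_0\times\Gamma$ over $K$, where $G_0$ has order prime to $p$. For $y\in\Zp^\times$, let $\sigma_y\in\Gal(\Qp^{\rm ab}/\Qp^{\ur})$ be the element with cyclotomic character $y$. The map $y\mapsto\sigma_y|_{K_\infty}$ identifies $1+p\Zp$ with $\Gamma$. We fix a topological generator $\gamma_0$ of $\Gamma$ and put $T=\gamma_0-1$.

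All newforms will have trivial character. For a newform $f=\sum a_n\bq^n$ of weight $k$, let $V_f$ be its self-dual $p$-adic Galois representation. Its determinant is the cyclotomic character, and an arithmetic Frobenius at $q$ has trace $a_qq^{1-k/2}$. Let $\cO$ be the ring of integers of a large enough $p$-adic coefficient field, $\varpi$ a uniformizer, and $\cO^{\ur}$ the completion of the maximal unramified extension of $\cO$. Let $A_f$ be the quotient of $V_f$ by a stable lattice. The symbol $\doteq$ means equality up to a unit.

\subsection{The residual representation}
Let $\rb:G_\QQ\to\GL_2(\FF)$ be a continuous representation, where $\FF\subset\Fb$ is the field generated by its traces. A \emph{lift} of $\rb$ is a newform $f$, of level dividing $Np^r$ for some $r$, such that $V_f$ reduces to $\rb$. We assume throughout that the prime-to-$p$ conductor $N_0$ of $\rb$ exceeds $3$, and that:
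\begin{itemize}
\item[\textbf{(img)}] the image of $\rb$ contains a conjugate of $\GL_2(\Fp)$;
\item[\textbf{(ss)}] $\rb$ has a non-ordinary lift of level prime to $p$ and of weight $k_0\le p-1$.
\end{itemize}
By level lowering there is a lift $g_0$ of weight $k_0$ and level $N_0$, which we fix. By \cite[Theorem 2.6]{Edi}, $\rb|_{G_{\Qp}}$ is absolutely irreducible. It is therefore tame, and
\begin{equation}\label{eq:H0}
H^0(\Qp^{\rm ab},\rb)=0 .
\end{equation}

\begin{remark}
Absolutely irreducible two-dimensional mod $p$ representations of $G_{\Qp}$ with cyclotomic determinant have $(p+1)/2$ inertial types. They correspond to the weights $2,4,\dots,p+1$. By the weight part of Serre's conjecture \cite{Edi}, \textbf{(ss)} excludes only the last type. It places no bound on the weights of the other lifts of $\rb$.
\end{remark}

\subsection{The $p$-adic $L$-function}\label{subsec:L}
Let $M$ divide a power of $N$. Let $\Ig_M$ be the formal scheme over $\Zp$ that classifies ordinary elliptic curves $E$ with a cyclic subgroup of order $M$ and with trivialisations of both the connected and the \'etale part of $E[p^\infty]$. The diagonal torus of $\GL_2(\Zp)$ acts on it. For $y\in\Zp^\times$, \emph{the cusp $y$} is the Tate curve with the subgroup $\mu_M$ and with its canonical trivialisations multiplied by $\diag(y,1)$. A function that is invariant under the centre is determined by its expansions at these cusps.

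Let $h=\sum_{p\nmid n}c_n\bq^n$ be a $p$-adic cusp form of weight zero and tame level $\Gamma_0(M)$. For each continuous function $\psi$ on $\Zp^\times$ there is a function $h_\psi$ on $\Ig_M$, invariant under the centre, whose expansion at the cusp $y$ is
\[
\sum_{p\nmid n}c_n\,\psi(ny)\,\bq^n .
\]
On the locus where the two trivialisations have Weil pairing $u$, it is Katz's twist \cite{Katz} of $h$ by $n\mapsto\psi(n/u)$.

Fix an ideal $\fN$ with $\cO_K/\fN\cong\ZZ/N$. Let $x\in\Ig_M(W(\Fb))$ be given by an elliptic curve with CM by $\cO_K$, whose connected part is its $\p^\infty$-torsion, together with the subgroup of order $M$ of its $\fN^\infty$-torsion. Modulo the centre, these points form a torsor under $G_0\times\Gamma$.

\begin{defn}
Let $\sL_\fN(h)\in\cO^{\ur}[[\Gamma]]$ be the image under $\Zp^\times\to\Gamma$ of the measure $\psi\mapsto\sum_{s\in G_0}h_\psi(sx)$. For a lift $f$ of weight $k$ we put
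\[
h_f=\sum_{p\nmid n}a_nn^{-k/2}\bq^n,\qquad \sL(f)=\sL_\fN(h_f).
\]
\end{defn}

Up to a unit, $\sL(f)$ is the $p$-adic $L$-function of \cite{BDP,Bra}, in the form constructed in \cite[\S3]{CH}. Its square interpolates the central values $L(f/K,\chi,k/2)$ for characters $\chi$ of $\Gamma$ whose Hodge--Tate weight at $\p$ is at least $k/2$. Here the cyclotomic character has weight one.

\subsection{The main conjecture}
Let $\Sel(f)\subset H^1(K_\infty,A_f)$ be the group of classes that are trivial at all places not above $\p$. Let $\cX(f)$ be its Pontryagin dual, with the contragredient action of $\Gamma$. Characteristic ideals will be extended to $\cO^{\ur}[[\Gamma]]$.

\begin{theorem}[Kobayashi--Ota, Hsieh]\label{thm:KO}
Let $f$ be a lift of level prime to $p$. Then $\cX(f)$ is $\cO[[\Gamma]]$-torsion, $p^c\sL(f)^2\in\Char\cX(f)$ for some $c$, and $\mu(\sL(f))=0$.
\end{theorem}

These are \cite[Theorem 1.5]{KO} and \cite[Theorem B]{Hsi}; see also \cite[\S1.1]{LZ}. The first requires the image of Deligne's representation to contain all $g\in\GL_2(\Zp)$ with $\det g\in(\Zp^\times)^{k-1}$. This follows from \textbf{(img)}. Indeed, let $G'\subset G_\QQ$ be the preimage of $\GL_2(\Fp)$. By \cite{Car}, $V_f|_{G'}$ is defined over the closed ring $A$ generated by its traces. The map $\SL_2(\ZZ/p^2)\to\SL_2(\Fp)$ does not split, and $H^1(\SL_2(\Fp),\mathfrak{sl}_2)=0$ for $p\ge7$. Hence the image of $G'$ modulo $\m_A^2$ contains $\SL_2(A/\m_A^2)$, and so the image of $G'$ contains $\SL_2(A)$ by \cite{Bos}. Finally, the cyclotomic character maps $G'$ onto $\Zp^\times$.

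\begin{theorem}\label{thm:A}
Let $f$ be any lift of $\rb$. Then $\cX(f)$ is finitely generated over $\cO$, we have $\mu(\sL(f))=0$, and
\[
\sL(f)^2\in\Char\cX(f).
\]
The non-negative integer $2\lambda(\sL(f))-\lambda(\cX(f))$ does not depend on $f$.
\end{theorem}

Our second theorem uses the following cyclotomic statement, which concerns only forms of small weight and good reduction.
\begin{itemize}
\item[\textbf{(Kato)}] Kato's main conjecture \cite[Conjecture 12.10]{Kato} holds, on the component containing the central twist, for the newforms of weight $k_0$ and level prime to $p$ whose self-dual residual representation is $\rb$ or $\rb\otimes\epsilon_K$.
\end{itemize}

\begin{theorem}\label{thm:B}
If \textbf{\textup{(Kato)}} holds, then for every lift $f$ of $\rb$,
\[
\Char\cX(f)=\bigl(\sL(f)^2\bigr)\qquad\text{in }\cO^{\ur}[[\Gamma]].
\]
In particular, the equality holds if there is a prime $q\,\|\,N_0$ with $q\not\equiv-1\bmod p$ and $a_q(g_0)=-q^{k_0/2-1}$.
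\end{theorem}

The second assertion follows from the first and the main theorem of \cite{FW}. That theorem proves Kato's conjecture for a newform whose residual representation is absolutely irreducible, does not have semisimplification at $p$ a twist of $1\oplus\omega$, and is ramified at a prime $q$ exactly dividing the level with $a_q=-q^{k/2-1}$ and $q\not\equiv\pm1\bmod p$. We apply \textbf{(Kato)} only in Proposition~\ref{prop:unit}, to forms whose level is exactly divisible by $q$, and $\epsilon_K(q)=1$. A different proof of Kato's conjecture, for square-free level and weight less than $p$ under some further hypotheses, is given in \cite{CLW26}.

\begin{remark}
Let $f$ be a fixed newform of level $N>3$ with a prime $q\,\|\,N$ such that $a_q=-q^{k/2-1}$, and fix $K$. By Ribet's large image theorem, all our hypotheses on $p$ hold for all but finitely many of the non-ordinary primes that split in $K$.
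\end{remark}

\section{Heegner classes for arbitrary test vectors at $p$}

Put $\Omega=\FF[[\Gamma]]=\FF[[T]]$ and $\cK=\FF((T))$. Let $\cC\cong\cK/\Omega$ be the $\Omega$-module of locally constant functions $\Gamma\to\FF$. For a discrete $\Omega$-module $Y$ we write $\widehat Y=\Hom_\Omega(\cC,Y)$, so that $\widehat\cC=\Omega$. Put $H=H^1(K_\infty,\rb)$.

A prime $\ell\nmid6Np$ is \emph{admissible} if it is inert in $K$, $\ell\not\equiv\pm1\bmod p$, and $\rb(\mathrm{Frob}_\ell)$ has eigenvalues $\epsilon$ and $\epsilon\ell$ for a sign $\epsilon$. Then $\rb|_{G_{K_\ell}}=\FF\oplus\FF(1)$, and $H^1(K_\ell,\rb)$ is the sum of the unramified line $H^1(K_\ell,\FF)$ and the line $H^1(K_\ell,\FF(1))$. The prime $\ell$ splits completely in $K_\infty/K$. Choose a place above it and bases of the two lines. Taking the two coordinates of $\gamma z$ at this place, for all $\gamma\in\Gamma$, defines $\Omega$-linear maps
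\[
\fin_\ell,\ \partial_\ell:H\longrightarrow\cC .
\]
The letter $n$ will denote a square-free product of admissible primes. We call $n$ \emph{even} or \emph{odd} according to its number of prime factors.

\subsection{Shimura curves and Shimura sets}
Let $B_n$ be the quaternion algebra over $\QQ$ of discriminant $n$, with an Eichler order $\cO_n$ of level $N_0$ and an identification $\cO_n\otimes\Zp=M_2(\Zp)$. For $m\ge1$ consider the level
\[
\widehat\QQ^\times\cdot\prod_{q\ne p}\cO_{n,q}^\times\cdot\bigl(1+p^mM_2(\Zp)\bigr).
\]
There are no elliptic elements at this level, since the torsion of $B_n^\times/\QQ^\times$ is killed by $12$. Let $X_{n,m}$ be the associated Shimura set if $n$ is odd, and the associated proper Shimura curve over $\QQ$ if $n$ is even. We normalise canonical models so that the reciprocity law for CM points is that of the modular curves.

Let $\m$ be the ideal of $W(\FF)[T_q:q\nmid N_0pn]$ generated by $p$ and the $T_q-\operatorname{tr}\rb(\mathrm{Frob}_q)$. By Chebotarev's theorem, omitting finitely many $T_q$ changes neither the localisations at $\m$ nor the local Hecke algebras. For odd $n$, put $M_{n,m}=W(\FF)[X_{n,m}]_\m$. For even $n$, let $\Ta_{n,m}$ be the Tate module of the Jacobian of $X_{n,m}$, tensored with $W(\FF)$ and localised at $\m$. By \cite{Car} there is a two-dimensional representation $\rho_\TT$ over its Hecke algebra $\TT$, and $G_\QQ$ acts on $\Ta_{n,m}$ through $M_2(\TT)$. Thus $\Ta_{n,m}=\rho_\TT\otimes_\TT M_{n,m}$ for a $\TT$-module $M_{n,m}$. In both cases put
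\[
\Pi_n=\varinjlim_m\Hom_\FF(M_{n,m}/\m,\FF).
\]
This is a smooth representation of $\mathrm{PGL}_2(\Qp)$. We let $y\in1+p\Zp=\Gamma$ act on it by $\diag(y,1)$.

For odd $n$, a vector $v\in\Pi_n$ is a function on some $X_{n,m}$. For even $n$, it is an equivariant map $\Ta_{n,m}/\m\to\rb$. Since $H^0(X_{n,m,\overline\QQ},\FF)$ is Eisenstein, the Hochschild--Serre sequence shows that $v$ then comes from a unique class $c_v\in H^1_{\text{\'et}}(X_{n,m},\rb)$ killed by $\m$.

By a \emph{CM point} of $\varprojlim_mX_{n,m}$ we mean a point given by an embedding $K\subset B_n$ and an element $g\in\widehat B_n^\times$ such that $g_q^{-1}K_qg_q\cap\cO_{n,q}$ is the maximal order for $q\neq p$, and $g_p^{-1}ag_p=\diag(a_\p,a_{\p^c})$ for $a\in K\otimes\Qp$. The group $G_0\times\Gamma$ acts on CM points. Any two of them differ by this action and by Atkin--Lehner involutions at primes dividing $N_0n$. Choose a CM point $x_n$ and define
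\[
z_n(v)=\sum_{s\in G_0}(sx_n)^*c_v\in H\quad(n\text{ even}),\qquad
\theta_n(v)=\Bigl(\gamma\mapsto\sum_{s\in G_0}v(\gamma sx_n)\Bigr)\in\cC\quad(n\text{ odd}).
\]
Both maps are $\Omega$-linear in $v$, and $z_n(v)$ is unramified outside $Npn$.

\subsection{Level raising}
The next proposition extends the two reciprocity laws of \cite{BD} to all test vectors. Its proof follows the methods of \cite{Rib}.

\begin{proposition}\label{prop:raise}
Let $\ell\nmid n$ be admissible. There is a $\GL_2(\Qp)$-equivariant isomorphism $\Pi_n\cong\Pi_{n\ell}$ such that, for suitable CM points and all $v$:
\begin{itemize}
\item[(a)] if $n$ is even, then $\fin_\ell z_n(v)=\theta_{n\ell}(v)$;
\item[(b)] if $n$ is odd, then $\fin_\ell z_{n\ell}(v)=0$ and $\partial_\ell z_{n\ell}(v)=\theta_n(v)$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the integral models at $\ell$, and the description of the reductions of CM points, that are given in \cite[\S5]{BD} and for general level in \cite[\S\S1--2]{Nek12}. All maps below are compatible with change of $m$ and with $\GL_2(\Qp)$, so we drop $m$.

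Put $d_\ell=T_\ell^2-(\ell+1)^2$; it lies in $\m$. Over any of the local Hecke algebras that occur, a Frobenius element at $\ell$ has an eigenbasis $e_1,e_2$ with eigenvalues congruent to $\epsilon\ell$ and $\epsilon$. In this basis a generator of tame inertia acts by $\smat1u01$, where $u\in\m$ vanishes exactly on the $\ell$-old forms. This may be checked on each newform, using $\ell\not\equiv\pm1$.

(b) By \v Cerednik--Drinfeld, the Jacobian of $X_{n\ell}$ has split toric reduction over $K_\ell$. The dual graph has vertex set $X_n\times\ZZ/2$ and Laplacian $\smat{\ell+1}{-T_\ell}{-T_\ell}{\ell+1}$. The $\m$-part of the component group is therefore $M_n/d_\ell$. It is also the cokernel of monodromy. The toric part of $\Ta_{n\ell}$ is $M_{n\ell}e_1$, so this cokernel is $M_{n\ell}/u$. We obtain $M_n/\m\cong M_{n\ell}/\m$.

The Kummer class of a $K_\ell$-point of the Jacobian comes from the toric part, so its unramified coordinate vanishes. Its other coordinate is given by the image of the point in the component group. A CM point of $X_{n\ell}$ specialises to the component indexed by a CM point of $X_n$, compatibly with $G_0\times\Gamma$. This proves (b).

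(a) The supersingular points of $X_n$ modulo $\ell$ are rational over $\FF_{\ell^2}$ and form the set $X_{n\ell}$. CM points reduce to CM points, compatibly with $G_0\times\Gamma$. Projecting $\rb$ onto its summand $\FF$ turns $c_v$ into an $\FF$-torsor $P_v$ on the special fibre over $\FF_{\ell^2}$. Evaluating $P_v$ at the supersingular points defines a map $\Pi_n\to\Pi_{n\ell}$ that satisfies (a). We must show that it is bijective.

Let $X'$ be the curve with additional Iwahori level at $\ell$, with degeneracy maps $\pi_1,\pi_2$. Ihara's lemma says that $\pi_1^*+\pi_2^*$ is injective on the $\m$-part of geometric $H^1$ modulo $p$. For Shimura curves with arbitrary level at $p$, it is proved under \textbf{(img)} in \cite{MS}. The special fibre of $X'$ consists of two copies of that of $X_n$, crossing at the supersingular points, on which $(\pi_1,\pi_2)$ equals $(1,\mathrm{Fr})$ and $(\mathrm{Fr},1)$. On each copy there is a canonical isomorphism $\pi_1^*P_v\cong\pi_2^*\mathrm{Fr}^*P_v$. The two agree at a supersingular point if $P_v$ splits there. So if $v$ maps to zero, they glue, and Ihara's lemma shows that $P_v$ is geometrically trivial. As $\rb$ is irreducible, $v=0$.

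It remains to compare dimensions. Write $\rho_{\TT'}\otimes M'$ for the localised Tate module of $X'$, and put $C=M'/(M'_{\rm old}+M'_{\rm new})$, where the old and new submodules are saturated. By Ihara's lemma the degeneracy maps identify both $M'_{\rm old}$ and $M'/M'_{\rm new}$ with $M_n^2$. The composite is $\smat{\ell+1}{T_\ell}{T_\ell}{\ell+1}$, so $C\cong M_n/d_\ell$. On the other hand, the localised character group of $X'$ is $M_{n\ell}$, and the monodromy pairing on it is the standard one, which is perfect. Hence $uM'$ is saturated and isomorphic to $M_{n\ell}$. It follows that $M'_{\rm new}=uM'$, while $M'_{\rm old}=\ker u$. Thus $C\cong uM'/u^2M'\cong M_{n\ell}/u$. So $M_n/\m$ and $M_{n\ell}/\m$ have the same dimension.
\end{proof}

\subsection{Divisible test vectors}
Put $r=k_0-2\le p-3$ and $\cV=\mathrm{Sym}^r\FF^2\otimes\det^{-r/2}$. Every eigenform of level $N_0$ that lifts $\rb$ is new, and its eigenvalues at primes dividing $N_0$ are determined by $\rb$ and the weight. So the multiplicity one theorem in weight less than $p$ \cite[Theorem 2.1]{FJ} shows that $\Hom_{\GL_2(\Zp)}(\cV,\Pi_1)$ is a line. By Proposition~\ref{prop:raise}, the same holds for every $\Pi_n$.

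Let $\Sigma\subset\Pi_1$ be the subrepresentation generated by $\cV$. It embeds in each $\Pi_n$, uniquely up to a scalar, and Atkin--Lehner involutions act on its image by scalars. The restrictions of $z_n$ and $\theta_n$ to $\Sigma$ are therefore independent of all choices, up to units of $\Omega$. In particular, the formulas of Proposition~\ref{prop:raise} hold on $\Sigma$ up to units, for all $n$ and $\ell$ at once.

\begin{lemma}\label{lem:div}
The $\Omega$-module $\Sigma$ is divisible.
\end{lemma}

\begin{proof}
Since $g_0$ is non-ordinary, $\Sigma$ is a quotient of the cokernel of the Hecke operator $T_p$ of \cite{BaL} on the compact induction of $\cV$. For a vertex $x$ of the Bruhat--Tits tree, let $\cV_x\subset\Sigma$ be the corresponding translate of $\cV$. For a neighbour $y$ of $x$, let $\cV_{y,x}\subset\cV_y$ be the line fixed by the pro-$p$ Iwahori subgroup of the edge. In the compact induction, the lines $\cV_{y,x}$ for fixed $x$ span a principal series representation of $\GL_2(\Fp)$, which contains $T_p\cV_x\cong\cV$. Their span $E_x$ in $\Sigma$ is therefore a twist of $\mathrm{Sym}^{p-1-r}$. A non-trivial unipotent element $g\in\GL_2(\Fp)$ fixing $y$ acts on $E_x$ by a single Jordan block of size $p-r\geq2$, with fixed line $\cV_{y,x}$. Hence $\cV_{y,x}\subset(g-1)E_x$.

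Suppose that $x$ and $y$ are at distances $m$ and $m-1$ from the apartment of the diagonal torus. Then $\diag(1+p^m,1)\in\Gamma$ fixes $x$ and induces such an element $g$. So $\cV_{y,x}\subset T\Sigma$. Each vertex $y$ has at least $p-1\geq r+1$ such neighbours $x$, and their lines span $\cV_y$. Thus $\Sigma=T\Sigma$.
\end{proof}

Let $v_0\in\cV$ be the middle monomial. It is fixed by the diagonal torus of $\GL_2(\Zp)$, and it is an eigenvector of $w=\smat0110$.

\begin{defn}
A \emph{tower} is an element $\bv\in\widehat\Sigma=\Hom_\Omega(\cC,\Sigma)$. It is \emph{symmetric} if $w\bv(\psi)=\pm\bv(\psi^\iota)$ for all $\psi\in\cC$, with a fixed sign, where $\psi^\iota(\gamma)=\psi(\gamma^{-1})$.
\end{defn}

A tower gives elements $z_n(\bv)\in\widehat H$ and $\theta_n(\bv)\in\Omega$. Every tower is a sum of two symmetric ones. By Lemma~\ref{lem:div}, every vector of $\Sigma$ lies in the image of a tower, and there is a symmetric tower $\bv_0$ that sends the constant function $1$ to $v_0$.

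\begin{lemma}\label{lem:tau}
If $\bv$ is symmetric and $n$ is even, then the image of $z_n(\bv):\cC\to H$ is stable under $\tau$.
\end{lemma}

\begin{proof}
The point $\tau x_n$ is the translate by $w$ of a CM point. So $\tau z_n(v)=u\,z_n(wv)$ on $\Sigma$ for some $u\in\Omega^\times$. The image of $\bv$ is stable under $w$.
\end{proof}

\section{A reciprocity law modulo $p$}

Put $H_\p=H^1(K_{\infty,\p},\rb)$. By \eqref{eq:H0} and local duality, $H_\p\cong\cC^2$. Let $\lambda_0=\lambda(\sL(g_0))$, and recall that $\mu(\sL(g_0))=0$. In this section we prove:

\begin{theorem}\label{thm:rec}
For every tower $\bv$ we have $\loc_\p z_1(\bv)\in T^{\lambda_0}\widehat H_\p$. Moreover, $\loc_\p z_1(\bv)\ne0$ for some symmetric tower $\bv$.
\end{theorem}

\subsection{The perfectoid Igusa tower}
Let $L$ be the completion of $\Qp^{\rm ab}$. Its tilt is $L^\flat=\Fb((t^{1/p^\infty}))$, where $t=\varepsilon-1$ and $\varepsilon=(\zeta_{p^m})_m$. Put $D=(\rb\otimes_{\Fp}L^{\flat,\rm sep})^{G_L}$. It has an $\FF$-linear bijective Frobenius $\varphi$, and an $\FF\otimes\Fb$-linear action of the $\sigma_y$. Since $\rb$ is tame at $p$, elements of $D$ are series $\sum d_st^s$ with rational exponents and with $d_s\in\rb\otimes\Fb$. By \eqref{eq:H0}, the exponent $0$ does not occur. Let $D^+$ consist of the series with positive exponents, and put $Q=D/D^+$. Elements of $Q$ are finite sums with negative exponents, and $\varphi$ multiplies exponents by $p$. In particular, $Q$ is torsion-free over $\FF[\varphi^{\pm1}]$.

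For a perfect $\Fp$-algebra $R$, the ring $R_L=(W(R)\widehat\otimes_{\Zp}\cO_L)[1/p]$ is perfectoid. Tilting \cite{Sch} and the Artin--Schreier sequence give
\begin{equation}\label{eq:AS}
H^1(R_L,\rb)=(R\widehat\otimes_{\Fp}D)/(\varphi-1)=(R\otimes_{\Fp}Q)/(\varphi-1),\qquad H^0(R_L,\rb)=0,
\end{equation}
because $\varphi$ is topologically nilpotent on $R\widehat\otimes D^+$. In the same way $H^1(L,\rb)=Q/(\varphi-1)$.

From now on, $R$ is the ring of functions on the perfection of $\Ig_{N_0}\otimes\Fp$. The canonical lift of the universal curve to $W(R)$ has $p$-divisible group $\mu_{p^\infty}\times\Qp/\Zp$. In fact $\operatorname{Spf}W(R)$ classifies ordinary curves with such an identification \cite[\S4.3]{CS}. Together with $\varepsilon$, it gives a basis of the Tate module over $R_L$, and hence maps
\[
j:\operatorname{Spec}R_L\longrightarrow X_{1,m}.
\]
Pullback by $j$ commutes with the diagonal torus and with the Hecke operators prime to $p$. Since $\sigma_a\varepsilon=\varepsilon^a$, we also have
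\begin{equation}\label{eq:gal}
\sigma_a(j^*c_v)=j^*c_{\diag(a,1)v}\qquad(a\in\Zp^\times).
\end{equation}

Let $h=\sum c_n\bq^n$ be the reduction of $h_{g_0}$. For locally constant $\psi:\Zp^\times\to\FF$ we have $h_\psi\in R\otimes\FF$. Let $\mathcal I$ be the set of operators consisting of $\m$, of $U_q-qc_q$ for $q\mid N_0$, and of $a-1$ for central $a\in\Zp^\times$. These operators kill $c_v$ for $v\in\Sigma$.

For a prime $q\nmid N_0p$, the Tate curve shows that $T_q$ acts on the coefficients $c_s(y)$ of the expansion at the cusp $y$ by
\begin{equation}\label{eq:hecke}
c_s(y)\longmapsto c_{s/q}(qy)+q\,c_{sq}(y/q).
\end{equation}
For $U_q$ the first term is omitted. By \textbf{(img)}, for each $m$ there is a prime $q\equiv1\bmod N_0p^m$ with $\operatorname{tr}\rb(\mathrm{Frob}_q)\neq2$. We call such a prime \emph{auxiliary}, with $m$ understood to be large.

\begin{lemma}\label{lem:eigen}
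The subspace $E\subset R\otimes\FF$ killed by $\mathcal I$ is $\bigoplus_{i\in\ZZ}\varphi^i\{h_\psi\}$, where $\psi$ runs over the locally constant functions.
\end{lemma}

\begin{proof}
By \eqref{eq:hecke}, each $\varphi^ih_\psi$ lies in $E$. Conversely, let $g\in E$. For an auxiliary prime $q$, the operator $T_q$ acts on the expansion of $g$ at any cusp by $c_s\mapsto c_{s/q}+c_{sq}$. So $g$ has neither poles nor constant terms. The relations \eqref{eq:hecke} now give $c_{np^i}(y)=c_n\cdot c_{p^i}(ny)$ for $p\nmid n$. Thus $g$ has the same expansions as $\sum_i\varphi^ih_{\psi_i}$, where $\psi_i(y)=c_{p^i}(y)$, and $\psi_i=0$ for $i\ll0$.

After applying a power of $\varphi$ and fixing the Weil pairing, $g$ becomes a mod $p$ cusp form on Katz's Igusa tower. If its ordinary projection were non-zero, $\rb$ would agree with the residual representation of an ordinary eigenform on some $G_{\QQ(\mu_{p^m})}$. This contradicts \eqref{eq:H0}. So a power of $U_p$ kills $g$, and $\psi_i=0$ for $i\gg0$.
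\end{proof}

\begin{proposition}\label{prop:delta}
There is a unique $\FF$-linear map $\delta:\Sigma\to Q$ such that $j^*c_v$ is represented, for large $m$, by
\[
\sum_{a\in(\ZZ/p^m)^\times}h_{\mathbf 1_{a+p^m\Zp}}\otimes\sigma_a\delta(v).
\]
It satisfies $\delta(\diag(a,1)v)=\sigma_a\delta(v)$ for $a\in\Zp^\times$, and $\delta\bigl(\smat1b01v\bigr)=\varepsilon^b\delta(v)$ for $b\in\Qp$.
\end{proposition}

\begin{proof}
The group \eqref{eq:AS} is the tensor product of $R\otimes\FF$ and $Q$ over the principal ideal domain $\FF[\varphi^{\pm1}]$, where $\varphi$ acts on the first factor by its inverse. Write $j^*c_v=\sum g_i\otimes y_i$, with the $y_i$ linearly independent over this ring. The torsion of $R\otimes\FF$ consists of functions with constant $\bq$-expansions, and the quotient by the torsion is flat. Since $\mathcal I$ kills $j^*c_v$, it sends each $g_i$ to such functions. For an auxiliary prime $q$, the operator $(T_q-2)/(\operatorname{tr}\rb(\mathrm{Frob}_q)-2)$ kills these functions and fixes $j^*c_v$. We may therefore assume that $g_i\in E$.

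As $Q$ is flat, $E\otimes_{\FF[\varphi^{\pm1}]}Q$ injects into \eqref{eq:AS}. By Lemma~\ref{lem:eigen}, it is the space of locally constant functions $\Zp^\times\to Q$. Let $\xi_v$ be the function that corresponds to $j^*c_v$. Then \eqref{eq:gal} reads
\[
\sigma_a\xi_v(y)=\xi_{\diag(a,1)v}(y)=\xi_v(ay).
\]
So $\delta(v)=\xi_v(1)$ has all the stated properties except possibly the last.

For the last, we restrict to the cusp $1$, that is, to $R'_L$ with $R'=\bigcup_i\Fp((\bq^{1/p^i}))$. The class becomes $\sum_{p\nmid n}c_n\bq^n\otimes\sigma_n\delta(v)$. Over $R'_L$, the map $j$ classifies the Tate curve with the basis $(\varepsilon,(\bq^{1/p^m})_m)$. Translation by $\smat1b01$ is induced by the automorphism of $R'_L$ whose tilt is $\bq\mapsto\varepsilon^b\bq$; compare \cite{Howe}. It follows that
\[
\sum_{p\nmid n}c_n\bq^n\otimes\sigma_n\Bigl(\delta\bigl(\smat1b01v\bigr)-\varepsilon^b\delta(v)\Bigr)=(\varphi-1)\eta
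\]
for some $\eta=\sum\bq^s\otimes\eta_s\in R'\otimes Q$. The exponents $s$ have bounded denominators, so $\eta_{p^i}=0$ for $i<0$. For $i\geq0$ we have $\eta_{p^i}=\varphi^i\eta_1$. The $\eta_s$ span a finite-dimensional space, so $\eta_1=0$. The coefficient of $\bq$ gives the formula.
\end{proof}

\begin{lemma}\label{lem:nonzero}
The map $\delta$ is not zero.
\end{lemma}

\begin{proof}
Suppose that $j^*c_v=0$ for all $v\in\Sigma$. Take $v\ne0$ fixed by the pro-$p$ Iwahori subgroup. As $\m$ is not Eisenstein, $c_v$ descends to that level. It gives a class on $X_1(N_0p)$ over $\QQ(\mu_p)$, which is geometrically non-zero. This curve has a semistable model over $\Zp[\mu_p]$, whose special fibre consists of two Igusa curves crossing at the supersingular points \cite[V.2]{DR}.

Consider the two affinoids of curves with good ordinary reduction. Over one of them, $j$ is the completion of a tower of finite \'etale Galois covers. Completion does not change finite \'etale covers of a henselian pair, and $H^0$ vanishes by \eqref{eq:AS}. So $c_v$ is trivial on this affinoid over $L$. The same argument for $\smat01p0v$ shows that it is trivial on the other.

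Let $P$ be any $\mu_p$-torsor obtained from $c_v$ by a linear form on $\rb$. We work over the ring of integers $\cO'$ of a large finite extension of $W(\Fb)[1/p]$, with maximal ideal $\m'$. The completed local ring at a node is $\mathcal A=\cO'[[x,y]]/(xy-\pi)$ with $\pi\in\m'$. Over the principal ideal domain $\mathcal A[1/p]$, the torsor $P$ is given by the $p$-th root of a unit
\[
c\,x^a\,u_+(x)\,u_-(y),\qquad c\in\cO'[1/p]^\times,\quad u_+\in1+x\cO'[[x]],\quad u_-\in1+y\cO'[[y]].
\]
This unit is a $p$-th power in $\cO'((x))^\wedge[1/p]$, because that field contains the ring of one of the affinoids. The multiplicative group of that field is the direct product
\[
\cO'[1/p]^\times\times x^\ZZ\times(1+x\cO'[[x]])\times(1+x^{-1}\m'\langle x^{-1}\rangle).
\]
So $c$, $x^a$ and $u_+$ are $p$-th powers in their factors. The other branch shows that $u_-$ is a $p$-th power in $1+y\cO'[[y]]$. Thus $P$ is trivial over $\mathcal A[1/p]$. The same argument applies at the cusps.

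It follows that $P$ extends to an \'etale torsor on the model that is trivial on both components of the special fibre. Its class therefore comes from the cohomology of the dual graph, and it is fixed by $G_{\Qp^{\rm ab}}$. But the classes of the torsors $P$ form a copy of the dual of $\rb$. This contradicts \eqref{eq:H0}.
\end{proof}

\subsection{Evaluation at CM points}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
The point $x$ of \S\ref{subsec:L} is the canonical lift of its reduction, and we may take $x_1$ to be its image under $j$. Evaluating Proposition~\ref{prop:delta} at the points $sx$, for $s\in G_0$, gives
\[
z_1(v)|_{G_L}=\int_{\Zp^\times}\sigma_y\delta(v)\,d\nu(y)\quad\text{in }Q/(\varphi-1),
\]
where $\nu$ is the $\FF\otimes\Fb$-valued measure $\psi\mapsto\sum_sh_\psi(sx)$. The measure $\nu$ is invariant under $\mu_{p-1}$, whose image lies in $G_0$. One of its components pushes forward to the reduction of $\sL(g_0)$. Frobenius permutes the components and preserves the torsor of CM points, so all components have the same order of vanishing at $T=0$. Let $e$ be the idempotent of the trivial character of $\mu_{p-1}$. We obtain a unit $u\in(\FF\otimes\Fb)[[\Gamma]]$ such that
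\begin{equation}\label{eq:rec}
z_1(v)|_{G_L}=u\,e\,\delta(T^{\lambda_0}v)\quad\text{in }Q/(\varphi-1).
\end{equation}
By \eqref{eq:H0}, $H_\p$ injects into $H^1(L,\rb)$. So $\loc_\p z_1(\bv)$ kills $\cC[T^{\lambda_0}]$, which is the first assertion.

By Lemma~\ref{lem:div} and \eqref{eq:rec}, for the second it is enough to find $y\in\delta(\Sigma)$ with $uey\notin(\varphi-1)Q$. By Lemma~\ref{lem:nonzero} there is $y_0\neq0$ in $\delta(\Sigma)$; let $s_0<0$ be its lowest exponent. By Proposition~\ref{prop:delta}, $\delta(\Sigma)$ is stable under $t^{1/p^i}=\varepsilon^{1/p^i}-1$. Take $y=t^{c/p^i}y_0$, with $i$ large and $0<c<p$. All its exponents lie in $p^{-i}\ZZ_{(p)}$. The lowest is $s=s_0+c/p^i$, which has $p$-adic valuation $-i$.

The group $\Zp^\times$ preserves the space of sums with exponents in $p^{-i}\ZZ_{(p)}$, and it preserves the filtration by exponents. On the graded piece of exponent $s$ it acts through $\mu_{p-1}$, by the twist by $\omega^c$ of its action in exponent $s_0$. For a suitable $c$, the element $uey$ therefore still has lowest exponent $s$, and all its exponents lie in $p^{-i}\ZZ_{(p)}$. Suppose that $uey=(\varphi-1)\eta$. Then $\eta$ has lowest exponent $s/p$. An exponent of $\eta$ of least $p$-adic valuation has valuation less than $-i$, and it occurs in $(\varphi-1)\eta$. This is a contradiction.
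\end{proof}

\section{The residual Selmer group}

Let $H(n)\subset H$ be the group of classes that are trivial above $N$, unramified outside $Npn$, and killed by $\fin_\ell$ for $\ell\mid n$. Put
\[
S(n)=\ker\bigl(\loc_\p:H(n)\to H_\p\bigr),\qquad d(n)=\dim_\FF S(n).
\]
The primes dividing $N$ are finitely decomposed in $K_\infty$, so the local cohomology above them is finite. Since $\cC$ is divisible, $z_n(\bv)\in\widehat{H(n)}$ for every tower $\bv$ and every even $n$.

\begin{theorem}\label{thm:res}
The group $S(1)$ is finite. If \textbf{\textup{(Kato)}} holds, then $d(1)\ge2\lambda_0$.
\end{theorem}

\subsection{Duality and the choice of primes}
The module $\operatorname{Ind}_K^\QQ(\rb\otimes\Omega)$ has a perfect alternating pairing with values in $\Omega(1)$. Local duality therefore gives symmetric $\Omega$-bilinear pairings on its local cohomology. At $p$, the summands at $\p$ and $\p^c$ are isotropic and dual to each other. At an admissible prime $\ell$, the pairing is a unit times $\fin_\ell(x)\partial_\ell(y)+\partial_\ell(x)\fin_\ell(y)$. The local conditions that define $S(n)$ are thus self-dual. The same holds over $\FF$ for $S(n)[T]\subset H^1(K,\rb)$, where the condition above $N$ is the unramified one.

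Let $\mathfrak l$ be a set of admissible primes not dividing $n$. Let $H^{\mathfrak l}(n)$ be defined as $H(n)$, but with no condition at $\mathfrak l$. Global duality \cite[Theorem 2.3.4]{MR} gives an exact sequence
\begin{equation}\label{eq:PT}
0\to\widehat{S(n)}\to\widehat{H^{\mathfrak l}(n)}\xrightarrow{(\loc_\p,\ \partial_\ell)}\widehat H_\p\oplus\Omega^{\mathfrak l}\to S(n)^\vee\to S_0^\vee\to0,
\end{equation}
where $S_0\subset S(n)$ consists of the classes that are trivial at $p$ and at $\mathfrak l$.

An $\FF$-linear form $\alpha$ on $H$ induces the $\Omega$-linear map $H\to\cC$, $z\mapsto(\gamma\mapsto\alpha(\gamma z))$, and hence a map $\widehat H\to\Omega$. We denote these by $\alpha$ too. We give the space of linear forms its profinite topology, and call $\alpha$ \emph{signed} if $\alpha\circ\tau=\pm\alpha$.

\begin{lemma}\label{lem:cheb}
\textup{(i)} Let $\alpha$ be signed and let $Y\subset H$ be a finite $\Omega$-submodule. There are infinitely many admissible $\ell$ such that $\partial_\ell=0$ and $\fin_\ell=\alpha$ on $Y$, for a suitable choice of place and basis.

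\textup{(ii)} Let $Y\subset H$ be a $\tau$-stable $\Omega$-submodule that does not contain the image of $y\in\widehat H$. Among the forms of a given sign that vanish on $Y$, those with $\alpha(y)\ne0$ are open and dense.
\end{lemma}

\begin{proof}
(i) We may assume that $Y$ is $\tau$-stable. It comes from a finite layer $K_m$ of $K_\infty$. Since $K$ ramifies at a prime not dividing $Np$, the field $F=K_m\QQ(\rb)$ has Galois group $\Gal(K_m/\QQ)\times\rb(G_\QQ)$. As $-1\in\rb(G_\QQ)$, restriction to $F$ is injective on $Y$. The $\Fp$-span of $\rb(G_\QQ)$ is $M_2(\FF)$, so the extension $F_Y/F$ cut out by $Y$ has Galois group $\Hom_\FF(Y,\rb)$.

Let $\epsilon$ be the sign of $\alpha$, and put $g=(\tau,\epsilon\diag(1,2))$. Lift $g$ to an element $\tilde g\in\Gal(F_Y/\QQ)$ of order prime to $p$. For $\beta\in\Hom_\FF(Y,\rb)$, a large prime $\ell$ with Frobenius $\beta\tilde g$ is admissible. Evaluating cocycles at $(\beta\tilde g)^2$ shows that the unramified coordinate at $\ell$ is the composite of $\beta\circ(1+\epsilon\tau)$ with $\rb\to\rb/(g^2-1)\cong\FF$. Every form of sign $\epsilon$ on $Y$ arises in this way.

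(ii) Let $Y'\cong\cC$ be the image of $y$ in $H/Y$. The forms of sign $\epsilon$ with $\alpha(y)=0$ are those that kill $(1+\epsilon\tau)Y'$. It suffices to show that this space is infinite. If it were finite, $\tau$ would act by $-\epsilon$ on a subspace of finite codimension in $Y'$. Since $\tau\gamma_0=\gamma_0^{-1}\tau$, the element $\gamma_0^2-1$ would kill a subspace of finite codimension. But its kernel on $\cC$ is finite.
\end{proof}

\begin{lemma}\label{lem:parity}
If $\fin_\ell\neq0$ on $S(n)[T]$, then $S(n\ell)[T]$ is its kernel. For even $n$, the dimension of $S(n)[T]$ is even. The corank of $S(1)$ is even.
\end{lemma}

\begin{proof}
Work with coefficients in $\FF$ or in $\cK$. By self-duality, the Selmer group with no condition at $\ell$ has as its image at $\ell$ one of the two isotropic lines. This gives the first assertion. It also shows that the dimension of $S(n)[T]$ and the corank of $S(n)$ both change by exactly one when a prime is added to $n$. By Lemma~\ref{lem:cheb}(i) there is an $n$ with $S(n)=0$. So it remains to show that $\dim S(1)[T]$ is even.

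By Theorem~\ref{thm:KO}, there is a character $\chi:\Gamma\to\cO^\times$ such that $H^1(K_w,V_{g_0}\otimes\chi)=0$ for all $w\mid N$, and such that the group of classes in $H^1(K,A_{g_0}\otimes\chi)$ that are unramified outside $Np$ and trivial at $N\p$ is finite. Its local conditions are self-dual on the symplectic representation $\operatorname{Ind}_K^\QQ(V_{g_0}\otimes\chi)$. By \cite{Fla} it has a non-degenerate skew-symmetric pairing, so its $\varpi$-torsion has even dimension. The level of $g_0$ is the conductor of $\rb$, so $A_{g_0}^{I_w}$ is divisible for $w\mid N$. Hence this $\varpi$-torsion is $S(1)[T]\otimes_\FF\cO/\varpi$.
\end{proof}

\begin{proposition}\label{prop:finite}
The group $S(1)$ is finite.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:rec}, there is a symmetric tower $\bv$ such that $z=z_1(\bv)$ has $\loc_\p z\ne0$. Suppose that $c\in\widehat{H(1)}$ is non-zero and trivial at both primes above $p$. Pair $c$ with $z_{\ell\ell'}(\bv)$. Global reciprocity and Proposition~\ref{prop:raise} give
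\[
\fin_\ell(c)\fin_{\ell'}(z)\doteq\fin_{\ell'}(c)\fin_\ell(z)
\]
for all admissible $\ell\ne\ell'$. By Lemmas~\ref{lem:tau} and~\ref{lem:cheb}(ii), there are signed forms with $\alpha(z)=0$, $\alpha(c)\neq0$ and $\alpha'(z)\ne0$. Let $\fin_\ell$ and $\fin_{\ell'}$ approach $\alpha$ and $\alpha'$. The left side keeps a bounded valuation and the right side tends to zero, which is absurd.

So $\widehat{H(1)}\otimes\cK$ embeds as an isotropic subspace of the four-dimensional local cohomology at $p$. Its dimension is at most two. Since $\loc_\p z\neq0$, the corank of $S(1)$ is at most one. By Lemma~\ref{lem:parity} it is zero.
\end{proof}

\subsection{The index of the Heegner class}
For even $n$ put $\mathbf z_n=z_n(\bv_0)$. Let $i(n)\le\infty$ be the supremum of the $i$ with $\loc_\p\mathbf z_n\in T^i\widehat H_\p$.

\begin{proposition}\label{prop:step}
Let $n$ be even, with $S(n)$ finite and non-zero. There is $n'=n\ell\ell'$ such that $S(n')$ is finite, $\dim S(n')[T]=\dim S(n)[T]-2$, and
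\[
2i(n')-d(n')=2i(n)-d(n).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:PT}, $\widehat{H(n)}$ is free of rank two and $\loc_\p$ is injective on it. The image of $\mathbf z_n$ is $\tau$-stable and its $T$-torsion has dimension at most one, whereas $\dim S(n)[T]\ge2$. By Lemma~\ref{lem:cheb}(ii), there is a signed form $\alpha$ with $\alpha(\mathbf z_n)=0$ that is non-zero on both $S(n)[T]$ and $\widehat{H(n)}$. There is also a signed form $\alpha'$ that is non-zero on the kernel of $\alpha$ in each of these two groups. Then $(\alpha,\alpha'):\widehat{H(n)}\to\Omega^2$ is injective. Let $c$ be the valuation of its determinant.

Let $b>c$ be a large integer. Choose $\ell$ such that $\fin_\ell$ agrees with $\alpha$ on $S(n)[T]$, and modulo $T^b$ on $\widehat{H(n)}$. By \eqref{eq:PT}, there is a unique $y_\ell\in\widehat{H^{\{\ell\}}(n)}\otimes\cK$ with $\loc_\p y_\ell=0$ and $\partial_\ell y_\ell=1$. Choose $\ell'$ such that $\fin_{\ell'}$ approximates $\alpha'$ in the same way, and such that $a=\fin_{\ell'}(y_\ell)\neq0$. Both choices are possible by Lemma~\ref{lem:cheb}. Lemma~\ref{lem:parity} gives the assertion on $S(n')[T]$.

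Define $y_{\ell'}$ in the same way as $y_\ell$. Global reciprocity for these two classes gives
\[
\fin_\ell(y_\ell)=\fin_{\ell'}(y_{\ell'})=0,\qquad\fin_\ell(y_{\ell'})\doteq a .
\]
Take $\mathfrak l=\{\ell,\ell'\}$ in \eqref{eq:PT}. There is a similar sequence for $S(n')$, with the same $S_0$ and with $\fin$ in place of $\partial$. The determinants of the two middle maps differ by a unit times $a^2$. So $S(n')$ is finite and
\[
d(n')=d(n)+2\ord_T(a).
\]

Write $\mathbf z_{n'}=x+\partial_\ell(\mathbf z_{n'})y_\ell+\partial_{\ell'}(\mathbf z_{n'})y_{\ell'}$. Then $x\in\widehat{H(n)}\otimes\cK$ and $\loc_\p x=\loc_\p\mathbf z_{n'}$. By Proposition~\ref{prop:raise}, $\partial_{\ell'}(\mathbf z_{n'})\doteq\fin_\ell(\mathbf z_n)$ and $\fin_\ell(\mathbf z_{n'})=0$, and the same holds with $\ell$ and $\ell'$ exchanged. Hence
\[
\fin_\ell(x)=ua\fin_\ell(\mathbf z_n),\qquad\fin_{\ell'}(x)=u'a\fin_{\ell'}(\mathbf z_n)
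\]
for units $u,u'$. If $\mathbf z_n=0$, then $x=0$ and $i(n)=i(n')=\infty$. Otherwise $i(n)$ is finite, and we may assume that $b-c>i(n)$. Since $\fin_\ell(\mathbf z_n)\in T^b\Omega$, the map $(\fin_\ell,\fin_{\ell'})$ sends $a^{-1}x-u'\mathbf z_n$ into $T^b\Omega^2$. So this element lies in $T^{b-c}\widehat{H(n)}$, and $i(n')=i(n)+\ord_T(a)$.
\end{proof}

\subsection{The rank zero input}
Since $k_0\le p-1$, the Fontaine--Laffaille extensions form an isotropic line $H^1_f$ in the plane $H^1(\Qp,\rb)$. It is the reduction of the Bloch--Kato condition of every crystalline lift of weight $k_0$ \cite[\S4]{BK}. Let $S_f(n)\subset H(n)[T]$ be the group of classes that lie in $H^1_f$ at both primes above $p$. The next argument is due to W.~Zhang \cite{Zha} in weight two; see \cite{Wang,DaR} for higher weight.

\begin{proposition}\label{prop:unit}
Assume \textbf{\textup{(Kato)}}. If $n$ is odd and $S_f(n)=0$, then $\theta_n(v_0)\ne0$.
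\end{proposition}

\begin{proof}
By the Deligne--Serre lemma, the line $\Hom_{\GL_2(\Zp)}(\cV,\Pi_n)$ is spanned, after extension of scalars, by the reduction of an integral eigenform $\phi$ of weight $k_0$ on $B_n$. Its toric period $\theta(\phi)\in\cO$ reduces to a non-zero multiple of $\theta_n(v_0)$. Let $g$ be the corresponding newform, of level $N_0n$. The $\varpi$-torsion of the Bloch--Kato Selmer group of $A_g$ over $K$ is $S_f(n)\otimes\cO/\varpi=0$. So $g$ and $g\otimes\epsilon_K$ have trivial Selmer groups over $\QQ$.

Let $\Omega^\pm_g$ be the integral periods of $g$. Let $t_\ell$ be the largest $t$ such that $A_g[\varpi^t]$ is unramified at $\ell$. In the Fontaine--Laffaille range, Kato's conjecture implies the $p$-part of the Bloch--Kato formula in rank zero; see \cite[\S14]{Kato} and \cite[\S1.3]{CLW26}. The Tamagawa factors of $g$ and $g\otimes\epsilon_K$ have total length $t_\ell$ at $\ell\mid n$, and they are trivial elsewhere. The periods of $g\otimes\epsilon_K$ are $\Omega_g^\mp$ up to units: twisting preserves integral modular symbols, and twisting twice is non-zero modulo $\varpi$ by Ihara's lemma. Hence
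\[
\ord_\varpi\frac{L(g/K,k_0/2)}{\pi^{k_0}\Omega_g^+\Omega_g^-}=\sum_{\ell\mid n}t_\ell .
\]

Let $\eta_g$ and $\eta_g^{\rm new}$ be the congruence numbers of $g$ in $S_{k_0}(\Gamma_0(N_0n))$ and in its $n$-new subspace. Hida's formula \cite{Hid}, with the freeness theorem of \cite{FJ}, gives $\langle g,g\rangle\doteq\eta_g\Omega_g^+\Omega_g^-$. As $k_0\le p-1$ and $\ell\not\equiv\pm1\bmod p$ for $\ell\mid n$, \cite[Theorem 1.1]{KimO} gives
\[
\ord_\varpi\eta_g=\ord_\varpi\eta_g^{\rm new}+\sum_{\ell\mid n}t_\ell .
\]
The explicit Waldspurger formula \cite{ChH,CST} reads
\[
\frac{L(g/K,k_0/2)}{\pi^{k_0}\langle g,g\rangle}\doteq\frac{\theta(\phi)^2}{\langle\phi,\phi\rangle}.
\]
Together these give $\theta(\phi)^2\doteq\langle\phi,\phi\rangle/\eta_g^{\rm new}$. The pairing on integral quaternionic forms is perfect, because $r<p$, so $\langle\phi,\phi\rangle$ divides $\eta_g^{\rm new}$. Since $\theta(\phi)$ is integral, it is a unit.
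\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Finiteness is Proposition~\ref{prop:finite}. By Proposition~\ref{prop:step} and induction, there is an even $n$ with $S(n)=0$ and
\[
2i(1)-d(1)=2i(n).
\]
By duality, $\loc_\p$ is an isomorphism from $\widehat{H(n)}$ to $\widehat H_\p$, and from $H(n)[T]$ to $H^1(K_\p,\rb)$. Let $x\in H(n)[T]$ map to a generator of $H^1_f$. Pairing $x$ with itself shows that $x$ also lies in $H^1_f$ at $\p^c$. So $S_f(n)$ is the line spanned by $x$.

Choose $\ell$ with $\fin_\ell(x)\neq0$. As in Lemma~\ref{lem:parity}, $S_f(n\ell)=0$. By Proposition~\ref{prop:unit}, $\fin_\ell(\mathbf z_n)\doteq\theta_{n\ell}(\bv_0)$ is a unit of $\Omega$. Hence $i(n)=0$ and $d(1)=2i(1)$. Theorem~\ref{thm:rec} gives $i(1)\ge\lambda_0$.
\end{proof}

\section{The main conjecture for all lifts}

We now return to characteristic zero. As in \cite{GV}, we first remove the Euler factors at $N$.

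Let $A$ be a finite local $\cO$-algebra with residue field $\cO/\varpi$. Let $\rho$ be a deformation of $\rb$ over $A$ that is unramified outside $Np$ and has cyclotomic determinant. Consider the Selmer complex \cite{Nek06} of $\rho\otimes A[[\Gamma]]$ over $K$, with the strict condition at $N\p$ and no condition at $\p^c$. It is perfect, commutes with base change, and has Euler characteristic zero. By \eqref{eq:H0}, its residual cohomology lies in degrees $1$ and $2$. It is therefore given by a square matrix over $A[[\Gamma]]$. Let $\sF(\rho)$ be the determinant of this matrix, which is well defined up to a unit.

For a discrete module $Y$ unramified outside $Np$, let $\Sel^N(Y)\subset H^1(K_\infty,Y)$ be the group of classes that are unramified outside $Np$ and trivial above $\p^c$. If $\rho$ is a lattice in $V_f$, then by duality the matrix presents $\Sel^N(A_f)^\vee$, and we write $\sF(f)$ for $\sF(\rho)$. In the same way, the reduction of $\sF(\rho)$ vanishes at $T=0$ to order $\dim\Sel^N(\rb)$.

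Complex conjugation exchanges $\p$ and $\p^c$. By Theorem~\ref{thm:res} and global duality, the sequence
\begin{equation}\label{eq:imp}
0\longrightarrow\tau S(1)\longrightarrow\Sel^N(\rb)\longrightarrow\bigoplus_{w\mid N}H^1(K_{\infty,w},\rb)\longrightarrow0
\end{equation}
is exact, since the dual compact Selmer group is torsion-free of rank zero. In particular $\Sel^N(\rb)$ is finite, so every $\sF(\rho)$ has non-zero reduction. For every lift $f$, the module $\Sel^N(A_f)^\vee$ is then finitely generated over $\cO$, and the analogue of \eqref{eq:imp} for $A_f$ is exact, with first term $\Sel(f)$.

For $q\mid N$, let $P_q(X)$ be the polynomial for which $P_q(q^{k/2-s})^{-1}$ is the Euler factor of $L(f,s)$ at $q$. Let $\gamma_q\in\Gamma$ be the Frobenius element at a prime above $q$, and put
\[
\mathcal E(f)=\prod_{q\mid N}P_q(\gamma_q)P_q(\gamma_q^{-1}).
\]
By \cite[Proposition 2.4]{GV}, $\mathcal E(f)$ generates the characteristic ideal of the dual of $\bigoplus_{w\mid N}H^1(K_{\infty,w},A_f)$, and $\mu(\mathcal E(f))=0$. Thus
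\begin{equation}\label{eq:alg}
(\sF(f))=\mathcal E(f)\cdot\Char\cX(f).
\end{equation}

On the analytic side, let $h_f^N=\sum_{(n,Np)=1}a_nn^{-k/2}\bq^n$, viewed in tame level $N^3$. Put
\[
\sL^N(f)=\sL_\fN(h_f^N)\,\sL_{\fN^c}(h_f^N).
\]
The form $h_f^N$ is obtained from $h_f$ by applying each $P_q$ to the operator $\bq\mapsto\bq^q$. This operator multiplies one of $\sL_\fN$ and $\sL_{\fN^c}$ by $\gamma_q$ and the other by $\gamma_q^{-1}$. The Atkin--Lehner involution at the tame level of $f$ shows that $\sL_{\fN^c}(h_f)\doteq\sL_\fN(h_f)$. Therefore
\begin{equation}\label{eq:an}
\sL^N(f)\doteq\mathcal E(f)\,\sL(f)^2 .
\end{equation}
By the $\bq$-expansion principle, the reduction of $\sL^N(f)$ depends only on $\rb$. It is non-zero by Theorem~\ref{thm:KO} for $g_0$.

\begin{lemma}\label{lem:divides}
For every lift $f$, the element $\sF(f)$ divides $\sL^N(f)$ in $\cO^{\ur}[[\Gamma]]$.
\end{lemma}

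\begin{proof}
If the level of $f$ is prime to $p$, this follows from Theorem~\ref{thm:KO}, \eqref{eq:alg} and \eqref{eq:an}, because $\mu(\sF(f))=0$.

In general, let $k$ be the weight of $f$ and fix $i\geq1$. Using the canonical subgroup, view $f$ as a section of $\omega^k$ on the ordinary locus of $X_0(N)$. Multiply it by a high power of $E_{p-1}^{2p^i}$. We find a classical form of level $N$ and weight $k'\equiv k\bmod 2(p-1)p^i$ that is congruent to $f$ modulo $p^i$. Let $\TT$ be the $\cO$-algebra generated by the $T_n$ with $(n,Np)=1$ on $M_{k'}(\Gamma_0(N))$, localised at the maximal ideal of $f$. It is reduced, finite and flat over $\cO$. Its points in characteristic zero are lifts of level prime to $p$, and $f$ defines a homomorphism $\TT\to\cO/p^i$.

Let $\rho_\TT$ be the self-dual representation over $\TT$. Define $\sL^N(\TT)$ from the $p$-adic form $\sum_{(n,Np)=1}T_nn^{-k'/2}\bq^n$. Divide $\sL^N(\TT)$ by $\sF(\rho_\TT)$ in $(\TT\otimes_\cO\cO^{\ur})[[T]]$, using Weierstrass division. By the first case, the remainder vanishes at every point of $\TT$ in characteristic zero, so it is zero. Under $\TT\to\cO/p^i$, the two elements specialise to $\sL^N(f)$ and, by \cite{Car}, to a unit times $\sF(f)$. Thus the remainder of $\sL^N(f)$ on division by $\sF(f)$ is divisible by $p^i$ for every $i$.
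\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have seen that $\sF(f)$ and $\sL^N(f)$ have non-zero reductions, and that these do not depend on $f$ up to units. With \eqref{eq:alg}, \eqref{eq:an} and Lemma~\ref{lem:divides}, this gives the first three assertions. It also gives
\[
2\lambda(\sL(f))-\lambda(\cX(f))=\lambda(\sL^N(g_0))-\dim\Sel^N(\rb),
\]
and the right side does not depend on $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The group $H^1(K_{\infty,w},\rb)\otimes\cO/\varpi$ surjects onto $H^1(K_{\infty,w},A_{g_0})[\varpi]$. So the last term of \eqref{eq:imp} has dimension at least $\lambda(\mathcal E(g_0))$. By Theorem~\ref{thm:res} and \eqref{eq:an},
\[
\dim\Sel^N(\rb)\ \ge\ 2\lambda_0+\lambda(\mathcal E(g_0))\ =\ \lambda(\sL^N(g_0)).
\]
The non-negative integer of Theorem~\ref{thm:A} is therefore zero. The quotient of $\sL(f)^2$ by a generator of $\Char\cX(f)$ has trivial $\mu$- and $\lambda$-invariants, so it is a unit.
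\end{proof}

The following deduction is Skinner's \cite{Ski}.

\begin{corollary}\label{cor:converse}
Assume \textbf{\textup{(Kato)}} and that $D_K$ is odd. Let $f$ be a lift of any weight and of level prime to $p$. Suppose that $H^1_f(K,V_f)$ is one-dimensional and has non-zero image in $H^1(K_\p,V_f)$. Then it is spanned by the Abel--Jacobi image of the generalised Heegner cycle attached to $f$ and the trivial character.
\end{corollary}

\begin{proof}
Let $x$ span $H^1_f(K,V_f)$. It is an eigenvector of $\tau$, so it is also non-zero at $\p^c$. Let $c\in H^1(K,V_f)$ be trivial outside $\p$. Global reciprocity for $c$ and $x$ shows that $c$ is crystalline at $\p$. So $c$ is a multiple of $x$ that vanishes at $\p^c$, and $c=0$. By \eqref{eq:H0} and the finiteness of $H^0(K_w,A_f)$ for $w\mid N$, the group $\Sel(f)^\Gamma$ is then finite. Theorem~\ref{thm:B} shows that $\sL(f)$ does not vanish at the trivial character. By \cite[Theorem 5.13]{BDP}, this value is a multiple of the Bloch--Kato logarithm of the class of the cycle. The class is therefore non-zero.
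\end{proof}

\begin{thebibliography}{CLW22}

\bibitem[BaL94]{BaL} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. \textbf{75} (1994).

\bibitem[BD05]{BD} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Zp$-extensions}, Ann. of Math. \textbf{162} (2005).

\bibitem[BDP13]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013).

\bibitem[BLV26]{BLV} M. Bertolini, M. Longo and R. Venerucci, \emph{The anticyclotomic main conjectures for elliptic curves}, Math. Ann. (2026).

\bibitem[BK90]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[Bos86]{Bos} N. Boston, appendix to B. Mazur and A. Wiles, \emph{On $p$-adic analytic families of Galois representations}, Compositio Math. \textbf{59} (1986).

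\bibitem[Bra11]{Bra} M. Brako\v cevi\'c, \emph{Anticyclotomic $p$-adic $L$-function of central critical Rankin--Selberg $L$-value}, Int. Math. Res. Not. (2011).

\bibitem[BCK21]{BCK} A. Burungale, F. Castella and C.-H. Kim, \emph{A proof of Perrin-Riou's Heegner point main conjecture}, Algebra Number Theory \textbf{15} (2021).

\bibitem[BL20]{BL} K. B\"uy\"ukboduk and A. Lei, \emph{Functional equation for $p$-adic Rankin--Selberg $L$-functions}, Ann. Math. Qu\'e. \textbf{44} (2020).

\bibitem[CST14]{CST} L. Cai, J. Shu and Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory \textbf{8} (2014).

\bibitem[CS17]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[Car94]{Car} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

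\bibitem[CH18]{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018).

\bibitem[CLW22]{CLW22} F. Castella, Z. Liu and X. Wan, \emph{Iwasawa--Greenberg main conjecture for nonordinary modular forms and Eisenstein congruences on $\mathrm{GU}(3,1)$}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[CLW26]{CLW26} F. Castella, Z. Liu and X. Wan, \emph{Kato's main conjecture for nonordinary modular forms}, preprint, arXiv:2608.29470.

\bibitem[CW24]{CW} F. Castella and X. Wan, \emph{Perrin-Riou's main conjecture for elliptic curves at supersingular primes}, Math. Ann. \textbf{389} (2024).

\bibitem[ChH18]{ChH} M. Chida and M.-L. Hsieh, \emph{Special values of anticyclotomic $L$-functions for modular forms}, J. Reine Angew. Math. \textbf{741} (2018).

\bibitem[CoW21]{ColW} P. Colmez and S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint, arXiv:2104.09200.

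\bibitem[DaR25]{DaR} E. Da Ronche, \emph{Kolyvagin's conjecture for modular forms at non-ordinary primes}, preprint, arXiv:2503.09955.

\bibitem[DR73]{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. \textbf{349}, Springer, 1973.

\bibitem[Edi92]{Edi} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992).

\bibitem[FJ95]{FJ} G. Faltings and B. Jordan, \emph{Crystalline cohomology and $\GL(2,\QQ)$}, Israel J. Math. \textbf{90} (1995).

\bibitem[Fla90]{Fla} M. Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. \textbf{412} (1990).

\bibitem[FW21]{FW} O. Fouquet and X. Wan, \emph{The Iwasawa main conjecture for universal families of modular motives}, preprint, arXiv:2107.13726.

\bibitem[GV00]{GV} R. Greenberg and V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000).

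\bibitem[Hid81]{Hid} H. Hida, \emph{Congruences of cusp forms and special values of their zeta functions}, Invent. Math. \textbf{63} (1981).

\bibitem[How06]{How} B. Howard, \emph{Bipartite Euler systems}, J. Reine Angew. Math. \textbf{597} (2006).

\bibitem[Howe20]{Howe} S. Howe, \emph{A unipotent circle action on $p$-adic modular forms}, Trans. Amer. Math. Soc. Ser. B \textbf{7} (2020).

\bibitem[Hsi14]{Hsi} M.-L. Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. \textbf{19} (2014).

\bibitem[Kat04]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[Katz76]{Katz} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. \textbf{104} (1976).

\bibitem[KiO23]{KimO} C.-H. Kim and K. Ota, \emph{On the quantitative variation of congruence ideals and integral periods of modular forms}, Res. Math. Sci. \textbf{10} (2023).

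\bibitem[KO20]{KO} S. Kobayashi and K. Ota, \emph{Anticyclotomic main conjecture for modular forms and integral Perrin-Riou twists}, Adv. Stud. Pure Math. \textbf{86} (2020).

\bibitem[LMX23]{LMX} A. Lei, K. M\"uller and J. Xia, \emph{On the Iwasawa invariants of BDP Selmer groups and BDP $p$-adic $L$-functions}, arXiv:2302.06553.

\bibitem[LZ24]{LZ} A. Lei and L. Zhao, \emph{On the BDP Iwasawa main conjecture for modular forms}, Manuscripta Math. \textbf{173} (2024).

\bibitem[LPV26]{LPV} M. Longo, M. R. Pati and S. Vigni, \emph{Anticyclotomic Iwasawa main conjectures for modular forms}, preprint, arXiv:2603.22483.

\bibitem[MS21]{MS} J. Manning and J. Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. \textbf{379} (2021).

\bibitem[MR04]{MR} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem[Nak23]{Nak} K. Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. \textbf{234} (2023).

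\bibitem[Nek06]{Nek06} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Nek12]{Nek12} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012).

\bibitem[Rib90]{Rib} K. Ribet, \emph{On modular representations of $\Gal(\overline\QQ/\QQ)$ arising from modular forms}, Invent. Math. \textbf{100} (1990).

\bibitem[Sch12]{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012).

\bibitem[Ski20]{Ski} C. Skinner, \emph{A converse to a theorem of Gross, Zagier, and Kolyvagin}, Ann. of Math. \textbf{191} (2020).

\bibitem[Wang20]{Wang} H. Wang, \emph{Indivisibility of Heegner cycles over Shimura curves and Selmer groups}, arXiv:2006.11640.

\bibitem[Zha14]{Zha} W. Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014).

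\end{thebibliography}

\end{document}
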